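\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ao}{A^{\circ}}

\title{Non--uniqueness of Minimizers in the Canham Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study embedded spheres in $\R^3$ that minimize the Willmore energy with
prescribed isoperimetric ratio. We prove that for some ratio there are two
minimizers which are not similar. Above this ratio all minimizers are prolate
surfaces of revolution, and for ratios close to that of the round sphere the
minimizer is unique. The proof starts from a linear rigidity estimate and an
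expansion around the sphere in a conformal parametrization. The resulting
description is then continued far from the sphere, by showing that prolate
solutions are strictly stable, modulo rigid motions, under all perturbations
that break the symmetry.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Willmore says that among closed surfaces in $\R^3$ the
round spheres alone minimize the bending energy
\[
W(\Sigma)=\frac14\int_\Sigma H^2\,d\mu ,
\]
where $H$ is the sum of the principal curvatures. To explain the shape of red
blood cells, Canham \cite{Ca} proposed to minimize $W$ with the area $|\Sigma|$
and the enclosed volume $V$ fixed. By scale invariance this amounts to
prescribing the reduced volume
\[
v(\Sigma)=6\sqrt\pi\,V\,|\Sigma|^{-3/2}\in(0,1].
\]
Minimizers are now known to exist for every genus and every $v\in(0,1)$; see
\cite{Sy,KMR,MS,KM}.

This paper concerns their \emph{uniqueness} in genus zero, the case of the red
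blood cell. Let $\beta(v)$ be the infimum of $W$ over smoothly embedded spheres
of reduced volume $v$. A \emph{minimizer} is such a sphere with $W=\beta(v)$.
We rely on the following existence theorem.

\begin{theorem}[Existence of minimizers {\cite{Sy}}]\label{thm:exist}
For every $v\in(0,1]$ there is a minimizer. The function $\beta$ is continuous
and strictly decreasing, with $\beta(1)=4\pi$ and $\beta(v)\to8\pi$ as
$v\downarrow0$.
\end{theorem}

Yu and Chen \cite{YC} conjectured that in genus zero and one the minimizer is
unique up to similarities for every $v$, and that in genus zero it is a surface
of revolution. On the other hand, the numerical computations of
Seifert--Berndl--Lipowsky \cite{SBL} among surfaces of revolution predict a
jump from elongated to biconcave shapes near $v=0.65$. To our knowledge, neither
uniqueness, non--uniqueness nor rotational symmetry has been proved in genus
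zero for any $v<1$.

On a sphere of revolution let $r$ be the distance to the axis, and let
$\kappa_1$ and $\kappa$ be the principal curvatures along the meridians and the
parallels, with respect to the outer normal. Put $q=\kappa_1-\kappa$. Near a
pole $\kappa$ is a smooth function of $r^2$ and $q=r\,d\kappa/dr$. Hence $q/r^2$
extends to the poles, and as an element of $C^0$ it depends smoothly on the
surface in the $C^4$ topology.

\begin{definition}
An embedded sphere is \emph{prolate} if it is a surface of revolution and $q<0$
away from the poles.
\end{definition}

Prolate surfaces need not be convex. Our main result answers the uniqueness
question in the negative.

\begin{theorem}[Non--uniqueness]\label{thm:main}
There is $v_*\in(\sqrt2-1,1)$ with the following properties.
\begin{enumerate}
\item For $v_*<v<1$, every minimizer is prolate.
\item For $v=v_*$, there are a prolate minimizer and a minimizer that is not
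prolate. In particular, the minimizer is not unique up to similarities.
\end{enumerate}
No minimizer with $v\le\sqrt2-1$ is prolate.
\end{theorem}

Close to the round sphere the conjecture is true. Write
$P_2=\frac12(3x_3^2-1)$ on $\Sp$.

\begin{theorem}[Uniqueness near the sphere]\label{thm:near}
There is $v_0<1$ such that for $v_0<v<1$ the minimizer is unique up to
similarities. It is prolate, and it is similar to a radial graph
$\{(1+w(x))x:x\in\Sp\}$ with
\[
w=\sqrt{\tfrac53(1-v)}\;P_2+O(1-v)\qquad\text{in }C^4(\Sp).
\]
\end{theorem}

We do not determine $v_*$ or the shape of the second minimizer at $v_*$. Whether
all minimizers with $v\le v_*$ are surfaces of revolution remains open.

\medskip
\textbf{A stability theorem.}
A minimizer with $v<1$ satisfies
\begin{equation}\label{eq:EL}
\mathcal E:=\Delta H+|\Ao|^2H+\lambda(H-h)=0,\qquad h=\frac{2|\Sigma|}{3V},
\end{equation}
with a multiplier $\lambda\ge0$, where $\Ao$ is the trace--free part of the second
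fundamental form $A$. Thus it is a critical point of
$\mathcal F=2W-\lambda|\Sigma|+\lambda hV$, with $\lambda$ and $h$ held fixed. Let
$L$ be the linearization of $-\mathcal E$ in the normal direction, so that
$\int\eta L\eta\,d\mu$ is the second variation of $\mathcal F$. The passage from
Theorem~\ref{thm:near} to Theorem~\ref{thm:main} rests on the next result, which
assumes neither minimality nor closeness to a sphere.

\begin{theorem}[Stability of prolate solutions]\label{thm:stab}
Let $\Sigma$ be a prolate solution of \eqref{eq:EL} with $\lambda\ge0$. If
$\eta\in C^\infty(\Sigma)$ has mean zero on every parallel, then
\[
\int_\Sigma\eta\,L\eta\,d\mu\ge0,
\]
with equality only if $\eta$ is the normal component of a Killing field of
$\R^3$.
\end{theorem}

\textbf{Relation to earlier work.}
In genus one, uniqueness holds in the range of $v$ attained by conformal images
of the Clifford torus \cite{YC,MM,BY}. In genus zero, Kuwert--Li \cite{KL}
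described the degeneration of minimizers as $v\to0$. Near the round sphere, the
preference for prolate shapes goes back to formal expansions, see
Ou-Yang--Helfrich \cite{OH}, and Nagasawa--Takagi \cite{NT} constructed and
analyzed the bifurcating critical points. The new point in
Theorem~\ref{thm:near} is that it identifies the global minimizers. Stability
under symmetry--breaking perturbations was studied numerically in \cite{JSWW}.

\medskip
\textbf{Strategy of the proof.}
Near the sphere we follow the scheme used by Bi--Zhou \cite{BZ} for almost--CMC
surfaces. A rigidity theorem, here that of De Lellis--M\"uller, places the surface
in a conformal $W^{2,2}$--neighborhood of the sphere. In this gauge the area is
quadratic and the volume is cubic in the perturbation, and the two are expanded
against each other. In Section~2 this gives a bound for $\lambda$ that persists as
$v\to1$, although the constraint degenerates there. Smooth compactness of
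minimizers follows.

In Section~3 we linearize at the sphere. The spectral gap leaves only the
harmonics of degree two, and a cubic term selects the prolate one. Section~4
proves Theorem~\ref{thm:stab}. The difficulty is the second Fourier mode, which is
degenerate on the round sphere, and we treat it by an explicit sum of squares. In
Section~5 we deduce that being prolate is an open and closed condition among
minimizers. It holds for $v$ near $1$ and fails for small $v$, and this forces
non--uniqueness.

\section{Compactness of minimizers}

Let $\nu$ be the outer normal. For a variation with normal speed $\eta$,
\[
2\,\delta W=-\int(\Delta H+|\Ao|^2H)\eta\,d\mu,\qquad
\delta v=-\frac{3v}{2|\Sigma|}\int(H-h)\eta\,d\mu .
\]
If $v<1$, then $H$ is not constant, by Hopf's theorem. Hence a minimizer satisfies
\eqref{eq:EL} for a unique $\lambda$, and
$\delta W=-\lambda|\Sigma|\,\delta v/(3v)$. Since $\beta$ is decreasing,
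$\lambda\ge0$. The differentials of area and volume are independent, so the
second--order condition for a constrained minimum reads
\begin{equation}\label{eq:second}
\int\eta L\eta\,d\mu\ge0\qquad\text{whenever }\int\eta\,d\mu=\int H\eta\,d\mu=0 .
\end{equation}

By Gauss--Bonnet, $\|\Ao\|_{L^2}^2=2W-8\pi$. We use the following known facts
about a smoothly embedded sphere $\Sigma$ of area $4\pi$. In (a) and (b),
$f:\Sp\to\Sigma$ is an orientation preserving conformal parametrization with
$df\otimes df=e^{2u}g_{\Sp}$, and $f_0(x)=x$.
\begin{itemize}
\item[(a)] If $W\le8\pi-\alpha$ with $\alpha>0$, one can choose $f$ with
$\|u\|_{L^\infty}\le C(\alpha)$. See \cite{Sch} and \cite[Section~2.2]{JMOS}.
\item[(b)] If $\|\Ao\|_{L^2}$ is small, then after a translation one can choose
$f$ with $\|f-f_0\|_{W^{2,2}}+\|u\|_{L^\infty}\le C\|\Ao\|_{L^2}$ \cite{DM1,DM2}.
\item[(c)] There is $\varepsilon_0>0$ such that
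$\int_{\Sigma\cap B_\varrho}|A|^2<\varepsilon_0$ implies
\[
\|A\|^2_{L^\infty(B_{\varrho/2})}\le
C\bigl(\|\Delta H+|\Ao|^2H\|_{L^2(B_\varrho)}
+\varrho^{-2}\|A\|_{L^2(B_\varrho)}\bigr)\|A\|_{L^2(B_\varrho)}
\]
\cite[Theorem~2.10]{KS}. Moreover $|\Sigma\cap B_\varrho|\le CW\varrho^2$ for
every ball \cite{Si}.
\end{itemize}
We also use that a closed immersed surface with $W<8\pi$ is embedded \cite{LY}.

Throughout this section $\Sigma_k$ are minimizers of area $4\pi$ with $v_k<1$ and
$v_k\to\bar v\in(0,1]$. We parametrize them by maps $f_k$ as in (a), translated to
have mean zero, if $\bar v<1$, and as in (b) if $\bar v=1$. Derivatives and
integrals on $\Sp$ refer to the round metric, and subscripts $1,2$ denote
derivatives in an oriented orthonormal frame.

\begin{lemma}[No concentration]\label{lem:strong}
A subsequence of $f_k$ converges strongly in $W^{2,2}$ to a conformal map $f$
with bounded conformal factor and reduced volume $\bar v$.
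\end{lemma}

\begin{proof}
For $\bar v=1$ this follows from (b). Otherwise, $\Delta f_k=-e^{2u_k}H_k\nu_k$ is
bounded in $L^2$. A subsequence therefore converges weakly in $W^{2,2}$ and
strongly in $W^{1,p}$, $p<\infty$, to a conformal map $f$ with
$u\in L^\infty$. Area and volume converge, and
\[
W(f)=\frac14\int e^{-2u}|\Delta f|^2\le\lim W(f_k)=\beta(\bar v)<8\pi .
\]
Mollify $f$. Since $df\in W^{1,2}$, the Poincar\'e inequality shows that the
mollified differentials are uniformly close to the essential range of $df$. The
mollifications are thus uniformly nondegenerate immersions converging to $f$ in
$W^{2,2}$, and their energies, areas and volumes converge. They are eventually
embedded, so the continuity of $\beta$ gives $W(f)\ge\beta(\bar v)$. Hence
$e^{-u_k}\Delta f_k$ converges strongly in $L^2$, and so does $\Delta f_k$.
\end{proof}

\begin{lemma}[Bound for the multiplier]\label{lem:mult}
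The multipliers $\lambda_k$ are bounded.
\end{lemma}

\begin{proof}
Drop the index and consider the variation $f+tX$, with $X:\Sp\to\R^3$ smooth. The
variation of the metric is bounded by $C|\nabla X|$, and that of $A$ is the normal
part of the Hessian of $X$ in the induced metric, up to sign. Since
$|A|+|\nabla u|\le C|\nabla^2f|$, differentiating $\int|\Ao|^2d\mu$ gives
\begin{equation}\label{eq:dW}
|\delta W[X]|\le C\int_{\Sp}|\Ao|\bigl(|\nabla^2X|+|\nabla^2f||\nabla X|\bigr).
\end{equation}
Equation \eqref{eq:EL} reads
\begin{equation}\label{eq:weak}
2\,\delta W[X]=\lambda\,\Gamma[X],\qquad
\Gamma[X]:=\int_{\Sp}\nabla f\cdot\nabla X-h\int_{\Sp}X\cdot f_1\times f_2,
\qquad h=\frac2v .
\end{equation}

Suppose that $\bar v<1$ and $\lambda_k\to\infty$ along a subsequence. By
\eqref{eq:dW} and \eqref{eq:weak}, the limit in Lemma~\ref{lem:strong} solves
$-\Delta f=h\,f_1\times f_2$. It is then a smooth immersed sphere of constant mean
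curvature, hence round. This contradicts $\bar v<1$.

Now let $\bar v=1$. The radial graph of $1+\rho P_2$ has
\begin{equation}\label{eq:comp}
v=1-\tfrac35\rho^2+O(\rho^3),\qquad W=4\pi+O(\rho^2).
\end{equation}
Therefore $\delta:=\|\Ao\|_{L^2}$ satisfies $\delta^2\le C(1-v)$. We take
$X=f-f_0$. By (b), $\|X\|_{W^{2,2}}\le C\delta$ and $|\nabla X|\le C$. Thus
$|\nabla^2f||\nabla X|\le C(|\nabla X|+|\nabla^2X|)$, and \eqref{eq:dW} yields
$|\delta W[X]|\le C(1-v)$.

To compute $\Gamma[X]$, expand the Dirichlet energy and the signed volume:
\[
\frac12\int|\nabla(f_0+tX)|^2=4\pi+tD_1+t^2D_2,\qquad
V(f_0+tX)=\frac{4\pi}3+tV_1+t^2V_2+t^3V_3 .
\]
Here $D_1=2V_1$, because $-\Delta f_0=2f_0$. Also $|V_j|\le C\delta^j$. At $t=1$
the map is conformal, so
\[
D_1+D_2=0,\qquad V_1+V_2+V_3=-\tfrac{4\pi}3(1-v).
\]
Consequently
\begin{align*}
\Gamma[X]&=D_1+2D_2-h(V_1+2V_2+3V_3)\\
&=\tfrac{16\pi}3(1-v)-2V_3+O\bigl((1-v)\delta\bigr)
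=\tfrac{16\pi}3(1-v)+O\bigl((1-v)^{3/2}\bigr).
\end{align*}
Now \eqref{eq:weak} bounds $\lambda$.
\end{proof}

\begin{proposition}[Smooth compactness]\label{prop:cpt}
After translations, a subsequence of $\Sigma_k$ converges smoothly to a minimizer
of reduced volume $\bar v$, and $\lambda_k$ converges.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:strong}, the functions $|A_k|^2\le C|\nabla^2f_k|^2$ are
equi--integrable on $\Sp$. By the area bound in (c), there is $\varrho>0$ such
that $\int_{\Sigma_k\cap B_\varrho}|A_k|^2<\varepsilon_0$ for all $k$ and all balls
of radius $\varrho$. Lemma~\ref{lem:mult}, equation \eqref{eq:EL} and (c) then
bound $A_k$ uniformly. Elliptic estimates applied alternately to
\[
\Delta f=-H\,f_1\times f_2,\qquad
\Delta H=-e^{2u}\bigl(|\Ao|^2H+\lambda(H-h)\bigr)
\]
on $\Sp$ bound all derivatives of $f_k$. The limit is an immersion with
$W=\beta(\bar v)<8\pi$, hence an embedding.
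\end{proof}

\section{The minimizer near the round sphere}

In this section we prove Theorem~\ref{thm:near}. We scale the minimizers so that
$h=2$, which changes lengths by a factor tending to $1$ as $v\to1$. Let $E_l$ be
the space of spherical harmonics of degree $l$. By Proposition~\ref{prop:cpt} and
the implicit function theorem, a translate of any minimizer with $v$ close to $1$
is the radial graph of $1+w$, where $w\perp E_1$ and $w\to0$ smoothly as $v\to1$.

We regard $\mathcal F=2W-\lambda|\Sigma|+2\lambda V$ as a function of
$(w,\lambda)$. Its $L^2(\Sp)$--gradient $\mathcal G=-(1+w)^2\mathcal E$ is a smooth
map from a neighborhood of $\{0\}\times\R$ in $C^{4,1/2}\times\R$ to $C^{0,1/2}$.
The induced metric is $(1+w)^2g_{\Sp}+dw\otimes dw$, and to first order
$\Ao=-(\nabla^2w)^\circ$ and $H-2=-(\Delta+2)w$. With round derivatives, we obtain
\begin{equation}\label{eq:G}
\mathcal G=-(\Delta+\lambda)(H-2)-2\lambda w(H-2)-2|(\nabla^2w)^\circ|^2
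+O(\|w\|^3).
\end{equation}
In particular, the linearization at $w=0$ is $(\Delta+\lambda)(\Delta+2)$.

\begin{lemma}[Limit of the multiplier]
Along minimizers, $\lambda\to6$ as $v\to1$.
\end{lemma}

\begin{proof}
Take a sequence with $\lambda_k\to\bar\lambda$. By Schauder estimates, a
subsequence of $w_k/\|w_k\|_{C^0}$ converges to a nonzero solution $Y\perp E_1$ of
$(\Delta+\bar\lambda)(\Delta+2)Y=0$. Linearizing the normalization $|\Sigma|=3V$
gives $\int Y=0$. Hence $\bar\lambda=l(l+1)$ with $l\ge2$. If $\bar\lambda>6$, then
for large $k$ the second variation is negative on a five--dimensional space
corresponding to $E_2$. This contradicts \eqref{eq:second}.
\end{proof}

At $\lambda=6$ the linearization is invertible on $(E_1\oplus E_2)^\perp$. So for
small $Y\in E_2$ and $\lambda$ near $6$ there is a unique small
$\chi(Y,\lambda)\perp E_1\oplus E_2$ with
$\mathcal G(Y+\chi,\lambda)\in E_1\oplus E_2$. The map $\chi$ is smooth and
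$O(3)$--equivariant, and $\chi=O(|Y|^2)$. Put
\[
\Phi(Y,\lambda)=\mathcal F\bigl(Y+\chi(Y,\lambda),\lambda\bigr).
\]
For $v$ close to $1$, every minimizer has $w=Y+\chi(Y,\lambda)$, where $Y\ne0$ is a
critical point of $\Phi(\cdot,\lambda)$.

\begin{lemma}[Cubic expansion]\label{lem:cubic}
We have
\[
\Phi(Y,\lambda)=\Phi(0,\lambda)+2(6-\lambda)\int Y^2-8\int Y^3
+O\bigl(|\lambda-6||Y|^3+|Y|^4\bigr).
\]
\end{lemma}

\begin{proof}
Since $\Delta Y=-6Y$, we have $\int|\nabla Y|^2Y=3\int Y^3$. Multiplying Bochner's
formula $\frac12\Delta|\nabla Y|^2=|\nabla^2Y|^2-5|\nabla Y|^2$ by $Y$ gives
$\int|\nabla^2Y|^2Y=6\int Y^3$. Hence
$\int|(\nabla^2Y)^\circ|^2Y=-12\int Y^3$. As $H-2=4Y+O(|Y|^2)$,
equation \eqref{eq:G} yields
\[
D_Y\Phi[Y]=\int\mathcal G\,Y
=4(6-\lambda)\int Y^2+(24-8\lambda)\int Y^3+O\bigl(|\lambda-6||Y|^3+|Y|^4\bigr).
\]
Integrate this along rays.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
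After a rotation, $Y$ is a diagonal quadratic form,
\[
Y=\rho\bigl(\cos\alpha\;P_2+\sin\alpha\;\tfrac{\sqrt3}2(x_1^2-x_2^2)\bigr),
\qquad\rho>0 .
\]
Permutations of the coordinates act by $\alpha\mapsto\pm\alpha+2\pi j/3$. Moreover
$\int Y^2=\frac{4\pi}5\rho^2$ and $\int Y^3=\frac{8\pi}{35}\rho^3\cos3\alpha$. By
Lemma~\ref{lem:cubic},
\[
\Phi=\Phi(0,\lambda)+\tfrac{8\pi}5(6-\lambda)\rho^2+\rho^3\Psi(\rho,\alpha,\lambda),
\qquad\Psi(0,\alpha,6)=-\tfrac{64\pi}{35}\cos3\alpha,
\]
where $\Psi$ is smooth, and is even and $2\pi/3$--periodic in $\alpha$.

By symmetry, $\partial_\alpha\Psi$ vanishes on $\frac\pi3\mathbb Z$. For
$(\rho,\lambda)$ near $(0,6)$ it is $C^1$--close to a positive multiple of
$\sin3\alpha$, so it has no other zeros. Area and volume have the same symmetries,
so their $\alpha$--derivatives vanish on $\frac\pi3\mathbb Z$ too. Hence
\eqref{eq:second} applies to the variation in $\alpha$ and gives
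$\partial_\alpha^2\Psi\ge0$. Up to a permutation of the coordinates, it follows
that $\alpha=0$.

By the implicit function theorem, the remaining equation
$\rho^{-1}\partial_\rho\Phi=0$ determines a smooth function
$\lambda(\rho)=6-\frac{12}7\rho+O(\rho^2)$. Thus all minimizers with $v$ close to
$1$ lie, up to similarities, on the single smooth curve
\[
w_\rho=\rho P_2+\chi(\rho P_2,\lambda(\rho)),\qquad\rho>0 .
\]
As in \eqref{eq:comp}, the reduced volume along this curve is
$1-\frac35\rho^2+O(\rho^3)$, which is strictly decreasing for small $\rho>0$. This
proves uniqueness and the expansion of $w$. By equivariance, $w_\rho$ is
rotationally symmetric. Finally, $\Ao=-\rho(\nabla^2P_2)^\circ+O(\rho^2)$ gives
$q/r^2=-3\rho+O(\rho^2)$ uniformly, so the minimizer is prolate.
\end{proof}

\section{Stability of prolate solutions}

Let $\Sigma$ be an embedded sphere of revolution solving \eqref{eq:EL}. We use
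conformal coordinates $(r\cos\theta,r\sin\theta,z)$, with metric
$r^2(dt^2+d\theta^2)$ and $t\in\R$. A dot denotes $d/dt$. Write
\[
\dot r=rc,\qquad\dot z=rs,\qquad c=\cos\psi,\quad s=\sin\psi,
\]
where $\psi(-\infty)=0$ and $\psi(+\infty)=\pi$. Then $r\kappa=s$,
$r\kappa_1=\dot\psi$ and $H=2\kappa+q$, and
\begin{equation}\label{eq:codazzi}
\dot\kappa=cq,\qquad\dot H=\dot q+2cq,\qquad\dot c=-r^2\kappa(\kappa+q).
\end{equation}
We introduce the scale invariant quantities
\[
a=-rq,\qquad b=\lambda r^2 .
\]

\subsection{The shape of a prolate solution}

The first identity below is the well--known first integral of the shape equation;
see \cite{ZL}.

\begin{lemma}[First integral]\label{lem:ode}
We have
\begin{gather}
c\dot H+r^2\bigl(\tfrac12Hq\kappa+\lambda(\kappa-\tfrac h2)\bigr)=0,
\label{eq:first}\\
\ddot q=\bigl(4-b-2as-\tfrac12a^2\bigr)q .\label{eq:q}
\end{gather}
If $q\le0$ and $\Sigma$ is not round, then $q/r^2<0$ on all of $\Sigma$, including
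the poles.
\end{lemma}

\begin{proof}
By \eqref{eq:codazzi}, the derivative of the left side of \eqref{eq:first} is
$cr^2\mathcal E=0$. This side tends to zero at the poles, which proves
\eqref{eq:first}. Eliminating $h$ between \eqref{eq:EL} and \eqref{eq:first} gives
\[
\ddot H-2c\dot H=r^2q\bigl(2\kappa^2-\tfrac12q^2-\lambda\bigr).
\]
The left side equals $\ddot q+(2\dot c-4c^2)q$, and \eqref{eq:q} follows.

A nonpositive solution of \eqref{eq:q} either vanishes identically or has no zero.
Near the poles $r$ is comparable to $e^{-|t|}$, and the coefficient in \eqref{eq:q}
is $4+O(e^{-2|t|})$. A nontrivial decaying solution is therefore asymptotic to a
nonzero multiple of $e^{-2|t|}$.
\end{proof}

For the rest of this section $\Sigma$ is prolate and $\lambda\ge0$.

\begin{lemma}[Curvature bounds]\label{lem:shape}
We have $\kappa>h/2$ and $H>0$ on $\Sigma$. In particular $0<a<2s$. Moreover
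\begin{equation}\label{eq:lower}
W(\Sigma)>\pi\,(v+v^{-1})^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\dot\psi<\sin\psi$, the function $\psi$ can cross the values $0$ and $\pi$
only downwards. Its limits at $\pm\infty$ then force $0<\psi<\pi$.

By $\dot\kappa=cq$, the poles are strict local maxima of $\kappa$. At a minimum
point of $\kappa$ we therefore have $c=0$ and $\dot c\le0$, so $\kappa_1\ge0$ and
$H>0$ there. At this point \eqref{eq:first} gives $\lambda(\kappa-h/2)>0$. Hence
$\lambda>0$, and $\kappa>h/2$ everywhere. At the poles $H=2\kappa>0$. At any other
critical point of $H$, equation \eqref{eq:first} gives $Hq\kappa<0$. Thus
$\min H>0$, that is, $rH=2s-a>0$.

Finally, $\int\kappa^2>h^2|\Sigma|/4=4\pi v^{-2}$ and $\int\kappa\kappa_1=4\pi$. By
the Cauchy--Schwarz inequality,
\[
4W=\int\kappa^2+\int\kappa_1^2+8\pi
\ge\int\kappa^2+\frac{16\pi^2}{\int\kappa^2}+8\pi>4\pi(v^{-2}+v^2+2).
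\qedhere
\]
\end{proof}

Put $\omega=\dot q/q$. By Lemma~\ref{lem:ode}, $\omega$ is smooth and bounded, and
\begin{equation}\label{eq:sys}
\begin{gathered}
\dot s=c(s-a),\qquad\dot c=s(a-s),\qquad\dot a=a(\omega+c),\qquad\dot b=2cb,\\
\dot\omega=4-\omega^2-b-2as-\tfrac12a^2 .
\end{gathered}
\end{equation}

\subsection{The second variation}

The operator $L$ commutes with rotations about the axis and with reflections in
planes through it, so it preserves Fourier modes. For $m\ge1$ and
$\eta=r\,y(t)\cos m\theta$, write $\int\eta L\eta\,d\mu=\pi Q_m(y)$. The same form
governs the modes $\sin m\theta$. Define
\[
Dy=\ddot y-\omega\dot y+(a^2-as)y .
\]

\begin{lemma}[Factorization]\label{lem:Q}
If $r\,y\cos m\theta$ is smooth on $\Sigma$, then
\begin{equation}\label{eq:Q}
Q_m(y)=\int_\R(Dy)^2\,dt
+(m^2-1)\int_\R\Bigl(2\dot y^2+\bigl(m^2-1-b-\tfrac12a^2\bigr)y^2\Bigr)dt .
\end{equation}
\end{lemma}

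\begin{proof}
Under a normal variation, $\delta H=-\Delta\eta-|A|^2\eta$ and
$\delta|\Ao|^2=-2\langle\Ao,\nabla^2\eta\rangle+O(\eta)$, while the variation of
the operator $\Delta$ involves only $\eta$ and $\nabla\eta$. Hence
$L\eta=\Delta^2\eta+\langle B,\nabla^2\eta\rangle$ up to terms of order at most
one, where
\[
B=(|A|^2+|\Ao|^2+\lambda)\,g+2H\Ao
\]
and $g$ is the induced metric. A real symmetric operator of order at most one is a
multiplication operator. Since $L$ is symmetric, it follows that
$L\eta=\Delta^2\eta+\operatorname{div}(B\nabla\eta)+C_0\eta$ for some function
$C_0(t)$. The eigenvalues of $B$ along meridians and parallels satisfy
\[
r^2B_1=2s^2-4as+\tfrac52a^2+b,\qquad r^2B_2=2s^2+\tfrac12a^2+b .
\]
For compactly supported $y$ we thus have
\begin{align*}
Q_m(y)&=\int\bigl(\ddot y+2c\dot y+(c^2+\dot c-m^2)y\bigr)^2
-r^2B_1(\dot y+cy)^2-m^2r^2B_2\,y^2+C_0r^4y^2\\
&=\int\ddot y^2+\bigl(2+2m^2-b-\tfrac52a^2\bigr)\dot y^2
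+\bigl(m^4-m^2(2+b+\tfrac12a^2)+R\bigr)y^2,
\end{align*}
where $R(t)$ does not depend on $m$. So $Q_m-Q_1$ is the second term in
\eqref{eq:Q}. On the other hand, by \eqref{eq:sys},
\[
\int(Dy)^2=\int\ddot y^2+\bigl(4-b-\tfrac52a^2\bigr)\dot y^2+R'y^2
\]
for some function $R'(t)$. Therefore the operator associated with $Q_1$ differs
from $D^*D$ by a multiplication operator.

Both operators annihilate the positive function $\kappa$. For the first, this holds
because $r\kappa\cos\theta$ is the normal component of a translation. For the
second, \eqref{eq:codazzi} gives $D\kappa=\dot cq+(a^2-as)\kappa=0$. Hence the two
operators coincide, and \eqref{eq:Q} holds as an identity between differential
operators.

It remains to check that there are no boundary terms at the poles. For $m\ge2$,
$y$ and its $t$--derivatives are $O(r)$. For $m=1$, $y$ is bounded and its
$t$--derivatives are $O(r^2)$, so $Dy$ and its derivative are $O(r^2)$.
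\end{proof}

The case $m=2$ is the delicate one. On the round sphere with $\lambda r^2=6s^2$,
the form $Q_2$ vanishes at $y=s$. We therefore work with $\dot y-cy$, which
vanishes for this function, and use it as a test function for the second--order
equation \eqref{eq:q}. This use of a derivative as a test function is in the spirit
of Payne's comparison of plate and membrane eigenvalues \cite{Pa}.

\begin{proposition}[Positivity of the second mode]\label{prop:two}
If $r\,y\cos2\theta$ is smooth on $\Sigma$ and $y\not\equiv0$, then $Q_2(y)>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:Q}, $Q_2(y)=\int I\,dt$ with
\[
I=(Dy)^2+6\dot y^2+\bigl(9-3b-\tfrac32a^2\bigr)y^2 .
\]
We first subtract a total derivative. Put $p=\dot y-cy$ and $Z=\dot p-\omega p$, and
define
\begin{gather*}
e=1-2s^2-c\omega+\tfrac12as,\qquad\epsilon=a^2-\tfrac12as,\qquad
\zeta=\zeta_1\omega+c\,(b+\zeta_2),\\
\zeta_1=1-5s^2+as,\qquad\zeta_2=-10+4s^2+2as+\tfrac32a^2-4as^3 .
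\end{gather*}
Then $Dy=(Z+\epsilon y)+(cp+ey)$. Using $\dot y=p+cy$ and $\dot p=Z+\omega p$, we
find
\begin{equation}\label{eq:id}
I-\frac d{dt}\bigl(cp^2+2e\,py-\zeta y^2\bigr)
=(Z+\epsilon y)^2+M_{11}p^2+2M_{12}\,py+M_{22}y^2,
\end{equation}
where
\begin{align*}
M_{11}&=6+c^2-\dot c-2c\omega-2e,\\
M_{12}&=(6+\epsilon)c-\dot e-\omega e+\zeta,\\
M_{22}&=(e+\epsilon)^2-\epsilon^2+6c^2+9-3b-\tfrac32a^2+\dot\zeta+2c\zeta .
\end{align*}
The total derivative integrates to zero, since $c,e,\zeta$ are bounded and
$y,p\to0$ at the poles.

Next we compute the coefficients. From \eqref{eq:sys},
\begin{align*}
\dot e+\omega e&=c^2\omega+c\,(b-4-4s^2+7as),\\
\dot\zeta_1&=as\,\omega+c\,(-10s^2+12as-a^2),\\
\dot\zeta_2&=(2as+3a^2-4as^3)\,\omega+c\,(8s^2-4as+a^2-16as^3+12a^2s^2),\\
\dot\zeta+2c\zeta&=\zeta_1\dot\omega+(\dot\zeta_1+2c\zeta_1)\,\omega
+(4-5s^2+as)\,b+(2-3s^2+as)\,\zeta_2+c\dot\zeta_2 .
\end{align*}
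On substitution all terms containing $b$ cancel, and we obtain
\begin{align*}
M_{11}&=5+4s^2-2as,\\
M_{12}&=-(4s-a)s\omega+c\,\bigl(8s^2-\tfrac{11}2as+\tfrac52a^2-4as^3\bigr),\\
M_{22}&=4s^2\omega^2-4sc\,(4s-4a+as^2)\,\omega+16s^2c^2\\
&\qquad-4as\,(2+3s^2-7s^4)+a^2\bigl(4+\tfrac{19}4s^2-16s^4\bigr)+2a^3s .
\end{align*}

We now complete the square in $\omega$. Put
\[
T=s\omega-c\,\bigl(2s-2a+\tfrac12as^2\bigr),\qquad
\xi=a/s,\qquad\sigma=s^2,\qquad\gamma=c^2 .
\]
Then $M_{12}=-(4s-a)T+\frac12cas\,\Lambda$ and $M_{22}=4T^2+as\,N$, where
\begin{align*}
\Lambda&=(9+\xi)\gamma+(2\xi-3)\sigma,\\
N&=24-52\sigma+36\sigma^2
+\xi\bigl(-12+\tfrac{115}4\sigma-25\sigma^2+\sigma^3\bigr)+2\xi^2\sigma .
\end{align*}
Hence the right side of \eqref{eq:id} equals
\begin{equation}\label{eq:sos}
(Z+\epsilon y)^2+\bigl(2Ty-\tfrac12(4s-a)p\bigr)^2
+\Bigl[\bigl(5-\tfrac14a^2\bigr)p^2+cas\,\Lambda\,py+as\,N\,y^2\Bigr].
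\end{equation}

It remains to show that the form in brackets is positive definite. By
Lemma~\ref{lem:shape}, $0<\xi<2$ and $\sigma>0$. Since $\gamma+\sigma=1$, we can
rewrite $N$ as
\begin{align*}
N={}&(24-12\xi)\gamma^3+\bigl(20-\tfrac{29}4\xi+2\xi^2\bigr)\gamma^2\sigma\\
&+\bigl(4-\tfrac72\xi+4\xi^2\bigr)\gamma\sigma^2
+\bigl(8-\tfrac{29}4\xi+2\xi^2\bigr)\sigma^3 .
\end{align*}
Minimizing each coefficient in $\xi$ gives
$N\ge\sigma(13\gamma^2+3\gamma\sigma+\sigma^2)$. Also
$5-\frac14a^2\ge5\gamma+4\sigma$ and $|\Lambda|\le11\gamma+3\sigma$. Therefore
\begin{align*}
4\bigl(5-\tfrac14a^2\bigr)N
&\ge\sigma\,(260\gamma^3+268\gamma^2\sigma+68\gamma\sigma^2+16\sigma^3)\\
&>\sigma\,(242\gamma^3+132\gamma^2\sigma+18\gamma\sigma^2)
=2\sigma\gamma\,(11\gamma+3\sigma)^2\ \ge\ c^2as\,\Lambda^2 .
\end{align*}
This is the required discriminant inequality. So \eqref{eq:sos} is nonnegative, and
it is positive wherever $y\ne0$.
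\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Expand $\eta$ in Fourier modes with $m\ge1$. For $m=2$ the form is positive by
Proposition~\ref{prop:two}. For $m\ge3$, the equation for $\omega$ in
\eqref{eq:sys} and an integration by parts give
\[
\int2\dot y^2+\bigl(m^2-1-b-\tfrac12a^2\bigr)y^2
=\int\dot y^2+(\dot y-\omega y)^2+(m^2-5+2as)y^2 .
\]
So $Q_m$ is positive by \eqref{eq:Q}.

For $m=1$ we have $Q_1(y)=\int(Dy)^2\ge0$, and the solutions of $Dy=0$ form a space
of dimension two. The translation along the $x_1$--axis and the rotation about the
$x_2$--axis have normal components of the form $r\,y\cos\theta$, which lie in the
kernel of $L$. They are linearly independent. Otherwise $\Sigma$ would have a second
one--parameter group of symmetries and would be round. Hence they span the null
space of $Q_1$. The mode $\sin\theta$ is treated in the same way.
\end{proof}

\section{From stability to non--uniqueness}

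\begin{proposition}[Being prolate is open and closed]\label{prop:clopen}
Let $\Sigma_k$ be minimizers converging smoothly to a minimizer $\Sigma$ with
$v(\Sigma)<1$.
\begin{enumerate}
\item If infinitely many $\Sigma_k$ are prolate, then $\Sigma$ is prolate.
\item If $\Sigma$ is prolate, then $\Sigma_k$ is prolate for all large $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1) the axes converge along a subsequence. So $\Sigma$ is a surface of
revolution with $q\le0$, and Lemma~\ref{lem:ode} applies.

For (2), let $\mathcal K$ be the space of normal components on $\Sigma$ of Killing
fields. By the implicit function theorem, after rigid motions tending to the
identity, $\Sigma_k$ is the normal graph over $\Sigma$ of a function
$w_k\perp\mathcal K$, with $w_k\to0$ smoothly. The constants $\lambda_k,h_k$
converge to those of $\Sigma$.

Suppose that $\partial_\theta w_k\not\equiv0$ along a subsequence, and put
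$\eta_k=\partial_\theta w_k/\|\partial_\theta w_k\|_{L^2}$. Equation \eqref{eq:EL}
for $w_k$ is invariant under rotations about the axis of $\Sigma$. Differentiating
it in $\theta$ gives $L_k\eta_k=0$, where the coefficients of $L_k$ converge
smoothly to those of $L$. The function $\eta_k$ has mean zero on every parallel. It
is also orthogonal to $\mathcal K$, because $\mathcal K$ is rotation invariant. By
elliptic estimates, a subsequence converges to a nonzero solution of $L\eta=0$ with
the same two properties. This contradicts Theorem~\ref{thm:stab}.

Thus $\Sigma_k$ is a surface of revolution for large $k$. By Lemma~\ref{lem:ode},
$q/r^2$ is negative on the compact surface $\Sigma$. It is therefore negative on
$\Sigma_k$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A prolate minimizer satisfies $\pi(v+v^{-1})^2<8\pi$, by \eqref{eq:lower} and
Theorem~\ref{thm:exist}. Hence it has $v>\sqrt2-1$, which is the last assertion.
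Define
\[
v_*=\sup\{v\in(0,1):\text{some minimizer of reduced volume $v$ is not prolate}\}.
\]
The set is nonempty by what we have just shown, and $v_*<1$ by
Theorem~\ref{thm:near}. Assertion (1) holds by definition.

Choose minimizers of area $4\pi$ that are not prolate, with reduced volumes tending
to $v_*$. By Proposition~\ref{prop:cpt}, a subsequence converges smoothly, after
translations, to a minimizer $\Sigma^-$ of reduced volume $v_*$. By
Proposition~\ref{prop:clopen}(2), $\Sigma^-$ is not prolate.

Next choose minimizers of area $4\pi$ with $v_k\downarrow v_*$. They are prolate. By
Propositions~\ref{prop:cpt} and~\ref{prop:clopen}(1), a subsequence converges, after
translations, to a prolate minimizer $\Sigma^+$ of reduced volume $v_*$. In
particular $v_*>\sqrt2-1$. Similarities preserve the class of prolate surfaces, so
$\Sigma^+$ and $\Sigma^-$ are not similar.
\end{proof}

\begin{thebibliography}{JSWW}

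\bibitem[BZ]{BZ} Y.~Bi and J.~Zhou, \emph{Linear quantitative rigidity for
almost-CMC surfaces}, arXiv:2601.09457.

\bibitem[BY]{BY} A.~Bostan and S.~Yurkevich, \emph{A hypergeometric proof that Iso
is bijective}, Proc. Amer. Math. Soc. 150 (2022).

\bibitem[Ca]{Ca} P.~B. Canham, \emph{The minimum energy of bending as a possible
explanation of the biconcave shape of the human red blood cell}, J. Theoret. Biol.
26 (1970).

\bibitem[DM1]{DM1} C.~De Lellis and S.~M\"uller, \emph{Optimal rigidity estimates
for nearly umbilical surfaces}, J. Differential Geom. 69 (2005).

\bibitem[DM2]{DM2} C.~De Lellis and S.~M\"uller, \emph{A $C^0$ estimate for nearly
umbilical surfaces}, Calc. Var. Partial Differential Equations 26 (2006).

\bibitem[JSWW]{JSWW} M.~Jari\'c, U.~Seifert, W.~Wintz and M.~Wortis,
\emph{Vesicular instabilities: the prolate-to-oblate transition and other shape
instabilities of fluid bilayer membranes}, Phys. Rev. E 52 (1995).

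\bibitem[JMOS]{JMOS} V.~Julin, M.~Morini, F.~Oronzio and E.~Spadaro, \emph{A sharp
quantitative Alexandrov inequality and applications to volume preserving geometric
flows in 3D}, arXiv:2406.17691.

\bibitem[KMR]{KMR} L.~Keller, A.~Mondino and T.~Rivi\`ere, \emph{Embedded surfaces
of arbitrary genus minimizing the Willmore energy under isoperimetric constraint},
Arch. Ration. Mech. Anal. 212 (2014).

\bibitem[KM]{KM} R.~Kusner and P.~McGrath, \emph{On the Canham problem: bending
energy minimizers for any genus and isoperimetric ratio}, Arch. Ration. Mech. Anal.
247 (2023).

\bibitem[KL]{KL} E.~Kuwert and Y.~Li, \emph{Asymptotics of Willmore minimizers with
prescribed small isoperimetric ratio}, SIAM J. Math. Anal. 50 (2018).

\bibitem[KS]{KS} E.~Kuwert and R.~Sch\"atzle, \emph{The Willmore flow with small
initial energy}, J. Differential Geom. 57 (2001).

\bibitem[LY]{LY} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its
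applications to the Willmore conjecture and the first eigenvalue of compact
surfaces}, Invent. Math. 69 (1982).

\bibitem[MM]{MM} S.~Melczer and M.~Mezzarobba, \emph{Sequence positivity through
numeric analytic continuation: uniqueness of the Canham model for biomembranes},
Comb. Theory 2 (2022).

\bibitem[MS]{MS} A.~Mondino and C.~Scharrer, \emph{A strict inequality for the
minimization of the Willmore functional under isoperimetric constraint}, Adv. Calc.
Var. 16 (2023).

\bibitem[NT]{NT} T.~Nagasawa and I.~Takagi, \emph{Bifurcating critical points of
bending energy under constraints related to the shape of red blood cells}, Calc.
Var. Partial Differential Equations 16 (2003).

\bibitem[OH]{OH} Z.-C. Ou-Yang and W.~Helfrich, \emph{Bending energy of vesicle
membranes: general expressions for the first, second, and third variation of the
shape energy and applications to spheres and cylinders}, Phys. Rev. A 39 (1989).

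\bibitem[Pa]{Pa} L.~E. Payne, \emph{Inequalities for eigenvalues of membranes and
plates}, J. Rational Mech. Anal. 4 (1955).

\bibitem[Sch]{Sch} R.~Sch\"atzle, \emph{Estimation of the conformal factor under
bounded Willmore energy}, Math. Z. 274 (2013).

\bibitem[Sy]{Sy} J.~Schygulla, \emph{Willmore minimizers with prescribed
isoperimetric ratio}, Arch. Ration. Mech. Anal. 203 (2012).

\bibitem[SBL]{SBL} U.~Seifert, K.~Berndl and R.~Lipowsky, \emph{Shape
transformations of vesicles: phase diagram for spontaneous-curvature and
bilayer-coupling models}, Phys. Rev. A 44 (1991).

\bibitem[Si]{Si} L.~Simon, \emph{Existence of surfaces minimizing the Willmore
functional}, Comm. Anal. Geom. 1 (1993).

\bibitem[YC]{YC} T.~Yu and J.~Chen, \emph{Uniqueness of Clifford torus with
prescribed isoperimetric ratio}, Proc. Amer. Math. Soc. 150 (2022).

\bibitem[ZL]{ZL} W.-M. Zheng and J.~Liu, \emph{Helfrich shape equation for
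axisymmetric vesicles as a first integral}, Phys. Rev. E 48 (1993).

\end{thebibliography}

\end{document}
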